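\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\pP}{{\mathbb P}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dd}{{\textup d}}
\newcommand{\kk}{\varkappa}
\newcommand{\sg}{{\mathfrak s}}
\newcommand{\uu}{{\mathfrak u}}

\theoremstyle{plain}
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{The inner scale of the two-dimensional Navier--Stokes system
with a white-in-time force and small viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the inner (dissipation) scale of stationary solutions of the
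two-dimensional Navier--Stokes system with viscosity $\nu\to0$ and a smooth
white-in-time force of size $\sqrt\nu$. For an open class of forces, which
includes some with only six Fourier modes, the scale is $\nu^{1/2}$. In
particular, high Sobolev norms of the stationary solution diverge as powers
of $\nu^{-1}$, with exponents that are sharp to leading order. The proof
combines a large deviation estimate, uniform in $\nu$, with an analysis of the
flow near a hyperbolic fluid trajectory.

\smallskip\noindent
{\bf AMS subject classification:} 35Q30, 35R60, 37L40, 60F10, 76F55

\smallskip\noindent
{\bf Keywords:} Navier--Stokes system, inviscid limit, inner scale,
degenerate noise, large deviations, exponential dichotomy
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}\label{S:0}

Consider the Navier--Stokes (NS) system on $\T^2=\R^2/2\pi\Z^2$,
\begin{equation}\label{0.1}
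\p_tu-\nu\Delta u+\langle u,\nabla\rangle u+\nabla p=\sqrt\nu\,\eta(t,x),
\qquad \operatorname{div}u=0,
\end{equation}
for velocity fields with zero mean. The force $\eta$ is white in time and
smooth in space. The equation for the vorticity $w=\nabla\wedge u$ reads
\begin{equation}\label{0.2}
\dd w=\bigl(\nu\Delta w-B(w,w)\bigr)\dd t+\sqrt\nu\,Q\,\dd W,\qquad
QW=\sum_{k\in\Z^2_*}b_kW_k\phi_k .
\end{equation}
Here $B(f,g)=Kf\cdot\nabla g$, the operator $K=\nabla^\perp\Delta^{-1}$ is
the Biot--Savart law, and the $W_k$ are independent Brownian motions. The
pair $\{\phi_k,\phi_{-k}\}$ consists of $\sqrt2\cos(k\cdot x)$ and
$\sqrt2\sin(k\cdot x)$. The factor $\sqrt\nu$ is only a choice of units:
after rescaling time and velocity, \eqref{0.1} becomes the system with force
$\eta$ and viscosity $\nu^{2/3}$.

For a fixed viscosity, the long-time behaviour of \eqref{0.2} is well
understood. A few forced modes suffice for uniqueness of the stationary
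measure \cite{HM,KS}, and under the same condition Nersesyan, Peng and Xu
\cite{NPX} established the Donsker--Varadhan large deviations principle. The
theory of turbulence concerns the limit $\nu\to0$, about which much less is
known. A stationary solution satisfies $\E\|\nabla w\|^2=\frac12\sum b_k^2$,
and its law converges along subsequences to invariant measures of the Euler
equation; see \cite{K04,GSV} and Chapter~5 of \cite{KS}. Higher Sobolev
norms are bounded above by negative powers of $\nu$.

A basic question is whether these norms really grow, that is, whether the
stationary flow has small scales. Kuksin made this precise through the
notion of \emph{inner scale} \cite{K99,BK}: it equals $\nu^{\gamma}$, where
$\gamma$ is the least exponent such that the Fourier modes well beyond
$\nu^{-\gamma}$ are smaller than any power of $\nu$. The inner scale is
known for the Burgers equation \cite{BK}, and power-law lower bounds on
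Sobolev norms are known for the damped and driven Schr\"odinger equation
\cite{K99,HK}. For the NS system, we are not aware of any earlier proof that
a Sobolev norm of the stationary solution is unbounded as $\nu\to0$ for a
fixed smooth $Q$. The flux laws of \cite{BCPW} are conditional. The papers
\cite{BCG} and \cite{SW} treat, respectively, passive scalars and
finite-dimensional models. The growth results for the Euler equation in
\cite{Den,KSv,Zla} concern specially prepared symmetric data.

The difficulty is that the Euler equation has many smooth solutions that
never create small scales, and a stationary solution could conceivably stay
close to them. This does happen if $b_k=0$ for $|k|>1$, when $w$ is a
four-dimensional Ornstein--Uhlenbeck process. We prove that an arbitrarily
weak forcing of one more wave vector changes the picture. Our hypothesis
involves two absolute constants $\kk_0>0$ and $k_0>1$.
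\begin{description}
\item[(G)] {\sl We have $\sum_k|k|^{2s}b_k^2<\infty$ for every $s$,
\[
\kk:=\sum_{|k|=1}|b_k^2-1|+\sum_{|k|>1}b_k^2<\kk_0,
\]
and $b_{k_*}b_{-k_*}\neq0$ for some $k_*$ with $|k_*|\ge k_0$.}
\end{description}
The noise may act on all modes. It may also be highly degenerate: the set
$\{\pm(1,0),\pm(0,1),\pm k_*\}$ is allowed, and it satisfies Condition~(H)
of \cite{NPX}. Multiples of such a noise are covered by a change of units.

Let $w$ be a stationary solution of \eqref{0.2}, and let $P_{>N}$ be the
projection to the modes $|k|>N$.

\begin{mtheorem}
Under Condition {\rm(G)}, the inner scale is $\nu^{1/2}$. That is, for
sufficiently small $\nu$,
\begin{align*}
\E\|P_{>\nu^{-\gamma}}w\|^2&\le\nu^{n}
 &&\text{for every $n$, if }\gamma>1/2,\\
\E\|P_{>\nu^{-\gamma}}w\|^2&\ge\nu^{n}
 &&\text{for some $n=n(\gamma)$, if }\gamma<1/2.
\end{align*}
\end{mtheorem}

Theorems~\ref{T:1.1} and~\ref{T:1.2} give more precise statements. The first
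bound is a stochastic version of a classical estimate \cite{HKR}; the second
is the new result. The scale $\nu^{1/2}$ is smaller than Kraichnan's
dimensional prediction \cite{Kra}, which is $\nu^{1/3}$ in our units. The
lower bound comes from events of probability at least $\nu^{C\kk}$. We do
not prove that a typical realisation has small scales, nor that enstrophy is
dissipated anomalously. Forces that are not dominated by the modes $|k|=1$
also remain open.

The proof has three parts. First, with probability at least $\nu^{C\kk}$,
the flow stays close to a strong cellular flow for about $\log\nu^{-1}$
turnover times. Here we use Marchioro's Lyapunov function \cite{Mar} and, as
in \cite{WS}, the quartic Casimir. Second, if the vorticity has no small
scales during such an episode, then there is a hyperbolic fluid trajectory,
and the vorticity gradient on it is determined by the \emph{future} force.
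Stretching at a saddle is also the mechanism of \cite{Den,KSv,Zla}, but here
no symmetry fixes the saddle, and the perturbation of the velocity is not
known to be small in the Lipschitz norm. Third, we construct two futures
with the same past whose hyperbolic trajectories pass, at the present time,
through practically the same point. They prescribe different gradients at
that point, which is impossible.

Section~\ref{S:1} reduces the results to three properties. The two
probabilistic ones are proved in Section~\ref{S:2}. Section~\ref{S:3}
studies the flow near a saddle, and Section~\ref{S:4} proves the third
property.

\subsubsection*{Notation}

The torus has total measure one, and all vorticities have zero mean.

\smallskip\noindent
$\|\cdot\|$ and $|\cdot|_p$ are the norms of $L^2$ and $L^p$, and
$\|f\|_s=\|(-\Delta)^{s/2}f\|$. Positive Sobolev indices are integers unless
indicated otherwise.

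\smallskip\noindent
$V$ is the span of the modes $|k|=1$, $\Pi$ is the projection to $V$, and
$\Pi^\perp=I-\Pi$. We write $a\in V$ as
\[
a=\alpha_1\cos(x_1-\varphi_1)+\alpha_2\cos(x_2-\varphi_2),\qquad
\alpha_j\ge0 .
\]
Note that $B(a,a')+B(a',a)=0$ for $a,a'\in V$.

\smallskip\noindent
$\ell=\log\nu^{-1}$, and $\nu$ is always sufficiently small. Constants
denoted by $C$ or $c$ do not depend on $\nu$. A constant is \emph{absolute}
if it depends on no parameter.

\section{Main results}\label{S:1}

\subsection{Growth of Sobolev norms}\label{S:1.1}

\begin{theorem}\label{T:1.1}
Assume {\rm(G)}. For all $s\ge1$ and $\e>0$,
\begin{equation}\label{1.1}
\E\|w\|_s^2\le C_{s,\e}\,\nu^{-s-\e}.
\end{equation}
For every $\gamma\in(0,1/2)$ there is $C_\gamma$ such that, for all large
$s$ and $\nu\le\nu_0(\gamma,s,Q)$,
\begin{equation}\label{1.2}
\E\|w\|_s^2\ge\nu^{\,C_\gamma-2\gamma s}.
\end{equation}
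\end{theorem}

The first part of the Main Theorem follows from \eqref{1.1} with large $s$.
For the second, use
\[
\E\|w\|_s^2\le\nu^{-2\gamma s}\E\|w\|^2+
\bigl(\E\|P_{>\nu^{-\gamma}}w\|^2\bigr)^{1/2}\bigl(\E\|w\|_{2s}^2\bigr)^{1/2}.
\]
By \eqref{1.2} with an exponent in $(\gamma,1/2)$ and $s$ large, the first
term on the right is negligible. It remains to apply \eqref{1.1}.

The bound \eqref{1.2} is derived from the following result.

\begin{theorem}\label{T:1.2}
For every $\gamma\in(0,1/2)$ there are $s_0$ and $C$, depending only on
$\gamma$, such that under {\rm(G)}, for $s\ge s_0$ and
$\nu\le\nu_0(\gamma,s,Q)$,
\[
\pP\Bigl\{\sup_{0\le t\le1}\|w(t)\|_s\ge\nu^{-\gamma s}\Bigr\}\ge\nu^{C\kk}.
\]
\end{theorem}

Indeed, $\|B(w,w)\|_s\le C\|w\|_1\|w\|_{s+1}$ and $\E\|w\|_1^2\le C$.
Integrating \eqref{0.2} in time and using stationarity, we get
\[
\E\sup_{0\le t\le1}\|w(t)\|_s\le C+C\bigl(\E\|w\|_{s+2}^2\bigr)^{1/2},
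\]
so Theorem~\ref{T:1.2} implies \eqref{1.2}.

\subsection{Proof of Theorem~\ref{T:1.2}}\label{S:1.2}

Fix $\gamma\in(0,1/2)$. Given $s$, $C_0\ge1$ and $\delta,\tau\in(0,1)$, set
\[
N=\nu^{-\gamma},\qquad T=C_0\ell,\qquad \chi(t)=\min\{1,\max\{t,0\}/\tau\}.
\]
Let $0<\mu\le\nu$ and $\nu^{1/2}/\ell\le\theta\le\nu^{1/2}$. On $[-T,T]$ we
consider solutions of
\begin{equation}\label{1.3}
\p_t(w-\xi)+B(w,w)=\mu\Delta w+\chi'(t)g .
\end{equation}
The path $\xi$ is continuous in time, smooth in space, and $\xi(0)=0$. The
function $g=g(x)$ is called the \emph{kick}. Put
\[
y=w-\xi,\qquad a=\Pi y,\qquad z=w-a,
\]
and let $\alpha_j(t)$, $\varphi_j(t)$ be the amplitudes and phases of
$a(t)$. A solution is a \emph{$\delta$-episode} if, for some constants
$\bar\alpha_1,\bar\alpha_2\in[1,\alpha_*]$,
\begin{align}
&\|\xi(t)\|_{C^s}\le\theta(1+|t|),\quad \|z(t)\|\le\delta,\quad
|\alpha_j(t)-\bar\alpha_j|\le\delta &&(|t|\le T),\label{1.4}\\
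&\int_{-t}^t\|\nabla z\|^2\,\dd t'\le\delta^2\,\frac{1+t}{T}
&&(0\le t\le T).\label{1.5}
\end{align}
The absolute constant $\alpha_*$ is fixed in Section~\ref{S:2.2}. A solution
is \emph{regular} if $\|w(t)\|_s\le N^s$ for $|t|\le T$.

If $w$ solves \eqref{1.3} without kick, let $w^g$ be the solution with the
same $\xi$ and kick $g$ that equals $w$ for $t\le0$. Given $M$, we define
six \emph{families}
\[
\bigl\{w^{\theta(\sigma g_1+g_2)}:\ \sigma\in\nu^3\Z,\ |\sigma|\le M\bigr\},
\]
indexed by $g_1\in\{\cos x_1,\sin x_1\}$ and
$g_2\in\{0,\cos(k_*\cdot x),\sin(k_*\cdot x)\}$.

Finally, let $w$ be the stationary solution of \eqref{0.2}, defined for all
$t\in\R$. For $R\ge1$, the function $\hat w(t)=R^{-1}w(t/R)$ solves
\eqref{1.3} with
\[
g=0,\qquad \mu=\nu/R,\qquad \xi=\sqrt\nu\,R^{-3/2}Q\hat W,
\]
where $\hat W$ has the law of $W$. We use the following properties.

\begin{description}
\item[Uniform bounds.] Inequality \eqref{1.1} holds, and
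$\E\sup_{0\le t\le1}\|w(t)\|^p\le C_p$ for every $p$.

\item[Cellular episodes.] For any $s,C_0,\delta$, there are $c_1$ and $C$,
depending only on $C_0$ and $\delta$, and $c_2=c_2(s,Q)$, with the following
property. If $R^2=c_1\kk\ell$ and $\theta=c_2\sqrt\nu\,R^{-3/2}$, then
$\hat w$ is a $\delta$-episode with probability at least $\nu^{C\kk}$.

\item[Loss of regularity.] There are absolute constants $M,k_0$, numbers
$s,C_0,\delta$ depending only on $\gamma$, and $\tau=\tau(k_*)$, such that
the following holds for $|k_*|\ge k_0$ and small $\nu$. If $w$ is a regular
$\delta$-episode without kick, then in at least one of its six families more
than one per cent of the members are not regular.
\end{description}

Choose the parameters as in the last two properties, and let $\mathcal B$ be
the event that $\hat w$ is not regular. The kick $\theta(\sigma g_1+g_2)$
amounts to shifting $\hat W$ by $c_2\chi\,Q^{-1}(\sigma g_1+g_2)$. The
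Cameron--Martin norm of this shift is bounded uniformly in $\nu$ and
$\sigma$. Hence each member of each family fails to be regular with
probability at most $C'\pP(\mathcal B)^{1/2}$. By Chebyshev's inequality and
the last two properties,
\[
\nu^{C\kk}\le\pP(\mathcal B)+600\,C'\,\pP(\mathcal B)^{1/2}.
\]
Cover $[-T/R,T/R]$ by $O(\sqrt\ell)$ unit intervals and use stationarity.
This proves the theorem for the chosen value $s=s_0$, with a larger $C$.

For $s>s_0$ we have $\|w\|_s\ge\|w\|_{s_0}^{s/s_0}\|w\|^{1-s/s_0}$. For any
$\e>0$, the event $\sup_{[0,1]}\|w\|>\nu^{-\e}$ has probability smaller than
any power of $\nu$. So the theorem holds for all $s\ge s_0$ with $\gamma-\e$
in place of $\gamma$. Since $\gamma$ and $\e$ are arbitrary, the proof is
complete. \qed

\section{Estimates for stationary solutions}\label{S:2}

In this section time is measured in units of $\nu^{-1}$, so that
\begin{equation}\label{2.1}
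\dd w=\bigl(\Delta w-\nu^{-1}B(w,w)\bigr)\dd t+Q\,\dd W .
\end{equation}
For fixed $\nu$, all Sobolev norms of a stationary solution have finite
moments (see Chapter~2 of \cite{KS}). This justifies the identities below.
We assume $\kk_0\le1/2$.

\subsection{Balance relations and uniform bounds}\label{S:2.1}

The nonlinearity conserves $\|w\|_{-1}^2$ and all integrals $\int f(w)$.
It\^o's formula for powers of $\|w\|^2$ therefore gives
$\E\sup_{[0,1]}\|w\|^p\le C_p$.

Marchioro's function $q(w)=\|w\|^2-\|w\|_{-1}^2$ lies between
$\frac12\|\Pi^\perp w\|^2$ and $\|\Pi^\perp w\|^2$. It satisfies
\[
\dd q+\|\nabla\Pi^\perp w\|^2\dd t\le\kk\,\dd t+\dd\mathcal M,\qquad
\dd\langle\mathcal M\rangle\le4\kk q\,\dd t,
\]
with a martingale $\mathcal M$. Hence $\E\|\nabla\Pi^\perp w\|^2\le\kk$. The
inequality is unchanged if a $V$-valued drift is added to \eqref{2.1} for
$t\ge0$. Thus, with or without such a drift,
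\begin{equation}\label{2.2}
\E\sup_{[t,t+1]}\|\Pi^\perp w\|^2+\E\int_t^{t+1}\|\nabla\Pi^\perp w\|^2
\le C\kk,\qquad t\ge0 .
\end{equation}

For even $p$, It\^o's formula gives
\begin{equation}\label{2.3}
\E\int w^{p-2}|\nabla w|^2=\frac12\E\int w^{p-2}\sum_kb_k^2\phi_k^2,
\qquad\text{where }\ \sum_kb_k^2\phi_k^2=4+O(\kk).
\end{equation}
Poincar\'e's inequality for $|w|^{p/2}$ and interpolation show that
$\int w^p\le C_p\int w^{p-2}|\nabla w|^2+C_p\|w\|^p$. Therefore
\begin{equation}\label{2.4}
\E\int\bigl(w^p+w^{p-2}|\nabla w|^2\bigr)\le C_p .
\end{equation}

\begin{proof}[Proof of \eqref{1.1}]
Let $p>2$ and $1/p+1/p'=1/2$. The Gagliardo--Nirenberg inequalities give
\[
|\langle B(w,w),w\rangle_s|\le C|w|_p\,|\nabla^sw|_{p'}\|w\|_s
\le C|w|_p\|w\|^{2-2\vartheta}\|w\|_{s+1}^{2\vartheta},\qquad
\vartheta=\frac{s+1/p}{s+1}.
\]
Insert this in the stationary balance for $\|w\|_s^2$, and apply Young's
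inequality and \eqref{2.4}. We obtain
$\E\|w\|_{s+1}^2\le C\nu^{-1/(1-\vartheta)}=C\nu^{-(s+1)/(1-1/p)}$. Now take
$p$ large.
\end{proof}

\begin{lemma}\label{L:2.1}
There are absolute constants $c_0,p_0>0$ such that, if $\kk_0$ is small,
both amplitudes of $\Pi w$ belong to $[c_0,1/c_0]$ with probability at least
$p_0$.
\end{lemma}

\begin{proof}
For $a\in V$ we have
\begin{equation}\label{2.5}
\|a\|^2=\tfrac12(\alpha_1^2+\alpha_2^2),\qquad
\int a^4=3\int a^2|\nabla a|^2=\tfrac32\|a\|^4+\tfrac34\alpha_1^2\alpha_2^2 .
\end{equation}
Let $a=\Pi w$ and $z=\Pi^\perp w$. By \eqref{2.3} with $p=2$, both
$\E\|w\|^2$ and $\E\|a\|^2$ equal $2+O(\kk)$. The balance for $\|w\|^4$ gives
\[
\E\|a\|^4\le\E\|w\|^2\|\nabla w\|^2
=\tfrac12\sum b_k^2\;\E\|w\|^2+\E\|Qw\|^2\le6+O(\kk).
\]
By \eqref{2.3} with $p=4$, we have $\E\int w^2|\nabla w|^2=4+O(\kk)$.
Replacing $w$ by $a$ in this integral changes its mean by $O(\kk^{1/2})$.
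For the worst term this follows from \eqref{2.4} and
\[
\E\int w^2|\nabla z|^2\le
\Bigl(\E\int w^4|\nabla z|^2\Bigr)^{1/2}\bigl(\E\|\nabla z\|^2\bigr)^{1/2};
\]
the other terms are bounded by H\"older's inequality. Now \eqref{2.5} gives
$\E\,\alpha_1^2\alpha_2^2\ge4-O(\kk^{1/2})\ge3$. All moments of $\alpha_j$
are bounded, so the lemma follows from the Paley--Zygmund inequality.
\end{proof}

\subsection{Cellular episodes}\label{S:2.2}

{\it Step 1: Change of measure.} Let $\Lambda\ge1$ be an absolute constant
to be chosen. Put
\[
v(t)=e^{-\Lambda t}w(t),\qquad t_*=\inf\{t\ge0:\|\Pi v(t)\|\ge4/c_0\},
\]
and define $S$ by $c_0e^{\Lambda(S-1)}=4R$. By Girsanov's theorem, there is
a measure $\tilde\pP$ under which $w(0)$ has the same law and $w$ solves
\eqref{2.1} on $[0,S]$ with a new Wiener process and the additional drift
\[
H(t)=(\Lambda+1)\,\Pi w(t)\,\mathbf 1_{t<t_*}.
\]
Since $\|H(t)\|\le C\Lambda e^{\Lambda t}$, we have
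\begin{equation}\label{2.6}
\E\bigl(\dd\tilde\pP/\dd\pP\bigr)^2\le e^{C_\Lambda R^2}.
\end{equation}

{\it Step 2: The shape of $\Pi w$ is preserved.} Under $\tilde\pP$ and for
$t<t_*$,
\[
\dd v=\bigl((\Delta-\Lambda)\Pi^\perp v-\nu^{-1}e^{\Lambda t}B(v,v)\bigr)\dd t
+e^{-\Lambda t}Q\,\dd\tilde W .
\]
For $n=2,4$, let $f$ be a function with bounded first and second derivatives
that equals $x^n$ for $|x|\le8/c_0$. This range contains the values of
$\Pi v$. The drift of $\int f(v)$ is bounded by
\[
C\bigl(\Lambda\|\nabla\Pi^\perp v\|+\|\nabla\Pi^\perp v\|^2+e^{-2\Lambda t}\bigr),
\]
and its quadratic variation has density at most $Ce^{-2\Lambda t}$. Also
$|\int f(v)-\int(\Pi v)^n|\le C\|\Pi^\perp v\|$. By \eqref{2.2}, the
oscillation of $\int(\Pi v)^n$ over $[t_1,t_*\wedge S]$ has
$\tilde\pP$-mean at most
\begin{equation}\label{2.7}
C\bigl(\sqrt{\Lambda\kk}+\Lambda^{-1/2}\bigr)e^{-\Lambda t_1}.
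\end{equation}

By \eqref{2.5}, these two integrals determine the unordered pair of
amplitudes of $\Pi v$, and they do so continuously. Choose $\Lambda$ large
and then $\kk_0$ small. By Lemma~\ref{L:2.1} and \eqref{2.7} with $t_1=0$,
the following event has $\tilde\pP$-probability at least $p_0/2$: $t_*>S$,
and the amplitudes of $\Pi v$ stay in $[c_0/2,2/c_0]$ on $[0,S]$. On this
event the amplitudes of $\Pi w/R$ lie in $[2,\alpha_*]$ for $t\in[S-1,S]$,
where $\alpha_*=8e^\Lambda c_0^{-2}$.

{\it Step 3: Choice of a window.} Let $t_0$ be an independent uniform point
of $[S-\frac34,S-\frac14]$. Centre the rescaling that defines $\hat w$ at
$t_0$. The interval $[-T,T]$ then corresponds to a window of length
$2\nu T/R\to0$. We bound the probabilities under $\tilde\pP$.

Since $R\to\infty$, \eqref{2.2} and \eqref{2.7} with $t_1=S-1$ show the
following. With probability tending to one on the event of Step~2, the
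quantity $\|\Pi^\perp\hat w\|$ and the oscillation of the amplitudes of
$\Pi\hat w$ are at most $\delta/2$ on $[-T,T]$.

The drift $H$ contributes $O(\nu|t|)$ to $\xi(t)$. Hence, for large $c_2$,
the first bound in \eqref{1.4} fails with probability at most $p_0/10$.

By \eqref{2.2} and the Hardy--Littlewood inequality, the maximal function of
$\|\nabla\Pi^\perp w\|^2\mathbf1_{[S-1,S]}$ at $t_0$ exceeds $C'\kk$ with
probability at most $p_0/10$, for an absolute $C'$. Otherwise,
\[
\int_{-t}^t\|\nabla\Pi^\perp\hat w\|^2\le\frac{2C'\kk\,t}{R^2}
=\frac{\delta^2t}{4T},\qquad\text{if we take }\ c_1=8C'C_0\delta^{-2}.
\]
As $z-\Pi^\perp\hat w=\Pi\xi$ is $O(\theta T)$, this gives \eqref{1.5}.

So for some deterministic $t_0$ we have a $\delta$-episode with
$\tilde\pP$-probability at least $p_0/5$. By \eqref{2.6} and the
Cauchy--Schwarz inequality, its $\pP$-probability is at least
$ce^{-CR^2}\ge\nu^{C''\kk}$. By stationarity it does not depend on $t_0$.
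\qed

\section{The flow near a saddle}\label{S:3}

From now on the arguments are deterministic. We choose the parameters in the
following order.
\begin{itemize}
\item $\e\in(0,1/10)$ and $\gamma'$ satisfy
$\gamma(1+4\e)<\gamma'<1/2$.
\item $n\ge5$ is odd, $(1-2\gamma)(n-3)/2\ge4\gamma$, and $C_0=2n+30$.
\item $s$ is so large that
\[
\frac{2(n+1)}{s-1}\le\e,\qquad \gamma\Bigl(2+\frac4{s-1}\Bigr)<1,\qquad
\gamma'\Bigl(1-\frac1s\Bigr)>\gamma .
\]
\end{itemize}
We write $o(1)$ for quantities that can be made arbitrarily small by taking
first $\delta$ small, depending only on $\gamma$, and then $\nu$ small. All
kicks are those of Section~\ref{S:1.2}, so
$\|\xi\|_{C^s}+\|\chi'g\|_{C^s}\le\nu^{1/3}$. For a regular episode,
interpolation gives $\|w\|_j+\|y\|_j\le CN^j$ for $j\le s$.

\subsection{Exponential dichotomy}\label{S:3.1}

We recall the roughness of exponential dichotomies \cite{Cop} in the form we
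need. Let $M_0$ be a diagonalisable matrix with real eigenvalues of modulus
at least $1$. Let $P_\pm$ be its spectral projections for the positive and
negative eigenvalues. Set $\Gamma(t)=e^{tM_0}P_-$ for $t>0$ and
$\Gamma(t)=-e^{tM_0}P_+$ for $t<0$.

\begin{lemma}\label{L:3.1}
Let $\zeta'=(M_0+M_1(t))\zeta+F$ on $[t_1,t_2]$. Assume that the integral of
$|M_1|$ over each unit interval is at most $\beta$, where $\beta$ is small.
Then
\begin{multline*}
\Bigl|\zeta(t)-\int_{t_1}^{t_2}\Gamma(t-t')F(t')\,\dd t'\Bigr|
\le C\beta\int_{t_1}^{t_2}e^{-|t-t'|/2}|F(t')|\,\dd t'\\
+Ce^{-(t-t_1)/2}|P_-\zeta(t_1)|+Ce^{-(t_2-t)/2}|P_+\zeta(t_2)| .
\end{multline*}
The constant $C$ and the admissible size of $\beta$ depend only on the
condition number of an eigenbasis of $M_0$.
\end{lemma}

\begin{proof}
Variation of constants gives
\[
\zeta=e^{(t-t_1)M_0}P_-\zeta(t_1)+e^{(t-t_2)M_0}P_+\zeta(t_2)
+\Gamma*F+\Gamma*(M_1\zeta).
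\]
Solve this equation by a Neumann series, using
\[
\int e^{-|t-t'|}|M_1(t')|e^{-|t'-t''|/2}\,\dd t'\le C\beta e^{-|t-t''|/2}.
\qedhere
\]
\end{proof}

\subsection{A hyperbolic trajectory}\label{S:3.2}

Choose $\sg=\pm1$ so that $\sg k_{*1}k_{*2}\le0$. The field
\[
Ka=\bigl(-\alpha_2\sin(x_2-\varphi_2),\ \alpha_1\sin(x_1-\varphi_1)\bigr)
\]
has a saddle $x_*(t)$, equal to $(\varphi_1,\varphi_2+\pi)$ if $\sg=1$ and to
$(\varphi_1+\pi,\varphi_2)$ if $\sg=-1$. Up to $O(\delta)$, its gradient at
$x_*$ is
\[
A_0=\sg\begin{pmatrix}0&\bar\alpha_2\\ \bar\alpha_1&0\end{pmatrix},
\]
with eigenvalues $\pm\lambda$, where
$\lambda=\sqrt{\bar\alpha_1\bar\alpha_2}\ge1$. The unstable coordinate and
the stable eigenvector of $A_0$ are
\begin{equation}\label{3.1}
\uu(x)=\sqrt{\bar\alpha_1}\,x_1+\sg\sqrt{\bar\alpha_2}\,x_2,\qquad
e_-=\bigl(\sqrt{\bar\alpha_2},\,-\sg\sqrt{\bar\alpha_1}\bigr).
\end{equation}
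By the choice of $\sg$, we have $|k_*\cdot e_-|\ge|k_*|$.

For a function of time on an interval $I$, let $[\,\cdot\,]_I$ be the
supremum of its $L^2$ norms over unit subintervals of $I$. By \eqref{1.5},
$[\|\nabla z\|]_{[-T,T]}\le C\delta$.

\begin{proposition}\label{P:3.2}
Let $w$ be a regular $2\delta$-episode and $u=Kw$. There is a solution of
$\dot X=u(t,X)$ on $[-T,T]$ with $|X-x_*|\le C\delta$, and a function $h(t)$
with $[h]_{[-20\ell,20\ell]}=o(1)$, such that for $|t|\le20\ell$
\begin{gather}
|u(t,x)-u(t,X)-A_0(x-X)|\le h(t)|x-X|\quad\text{if }|x-X|\le\delta^{1/2},
\label{3.2}\\
|\nabla^3y(t,X(t))|\le CN^{1+4\e}.\label{3.3}
\end{gather}
\end{proposition}

The $H^1$ bound on $z$ does not control $\nabla u$ pointwise, so \eqref{3.2}
is not a perturbative statement. It is proved by induction on scales.

\begin{proof}
{\it Step 1: The trajectory.} Since $B(a,a)=0$, we have
$\|\Pi B(w,w)\|\le C\|z\|$. Hence $|\dot x_*|\le C\delta$. The equation for
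$\rho=X-x_*$ is $\dot\rho=A_0\rho+F(t,\rho)$, where
\[
|F|\le C\bigl(\delta+\|\nabla z\|+\delta|\rho|+|\rho|^2\bigr).
\]
The map $\rho\mapsto\Gamma*F(\cdot,\rho)$ is compact and preserves a ball of
radius $C\delta$ in $C([-T,T])$. Schauder's theorem gives $X$.

{\it Step 2: Local norms.} Let $2/p=1+\e/2$ and $1/p'=1/p-1/2$. Let $B_r$ be
the disc of radius $r$ centred at $X(t)$, and $A(t,r)$ the mean of $\nabla u$
over $B_r$. Set
\begin{gather*}
m(t,r)=r^{1-2/p}\|\nabla y\|_{L^p(B_r)},\qquad
D(t,r)=r^{1-2/p}\|\nabla^2u\|_{L^p(B_r)},\\
h(t,r)=|A(t,r)-A_0|+D(t,r).
\end{gather*}
The entries of $\nabla^2u$ are singular integrals of $\nabla w$. Splitting
$\nabla y$ into dyadic annuli, we get for small $r$
\begin{equation}\label{3.4}
D(t,r)\le C\sum_{i\ge1,\ 2^ir\le1}2^{-i}m(t,2^ir)+Cr(1+\|\nabla y\|).
\end{equation}
The Sobolev--Poincar\'e and Morrey inequalities give, for $r/2\le r'\le r$,
\begin{gather}
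r^{1-2/p}\|\nabla u-A(t,r)\|_{L^{p'}(B_r)}+|A(t,r')-A(t,r)|\le CD(t,r),
\label{3.5}\\
\sup_{B_r}|u-u(t,X)-A_0(x-X)|\le Cr\,h(t,r).\label{3.6}
\end{gather}
Put $r_0=\delta^{1/2}$. For $r_0\le r\le1$, H\"older's inequality gives
$m(t,r)\le C(r+\|\nabla z\|)$, so $[m(\cdot,r)]\le Cr$. Also
\[
|A(t,r_0)-A_0|\le Cr_0+Cr_0^{-1/2}\|\nabla z\|,
\]
so $[A(\cdot,r_0)-A_0]=o(1)$.

{\it Step 3: Induction on scales.} Let $C_*$ be an absolute constant with
$|e^{tA_0}|\le C_*e^{\lambda|t|}$. For a large $b=b(\e)$, define
\[
C_*e^{\lambda L}=b/2,\qquad r_i=r_0b^{-i},\qquad I_i=[-T+iL,\,T-iL].
\]
We claim that
\begin{equation}\label{3.7}
[m(\cdot,r_i)]_{I_i}\le r_i^{1-\e}
\end{equation}
for all $i$ up to the first index with $r_i<1/N$. For $i=0$ this follows from
Step~2. Suppose it holds up to $i$, with $r=r_i\ge1/N$. By \eqref{3.4},
\eqref{3.5} and summation over dyadic radii,
\begin{equation}\label{3.8}
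[D(\cdot,r')]_{I_i}\le C_b\,r'^{\,1-\e}\quad(r\le r'\le r_0),\qquad
[h(\cdot,r)]_{I_i}=o(1).
\end{equation}

Let $t\in I_{i+1}$. By \eqref{3.6} and \eqref{3.8}, a fluid particle that is
in $B_{r/b}$ at time $t$ remains in $B_r$ during $[t-L,t+L]$. We have
\begin{equation}\label{3.9}
\p_ty+u\cdot\nabla y=f:=\mu\Delta y+\mu\Delta\xi-u\cdot\nabla\xi+\chi'g .
\end{equation}
Along the particle, $G=\nabla y$ therefore solves
\[
\dot G=-A_0^{\mathsf T}G-(\nabla u-A_0)^{\mathsf T}G+\nabla f .
\]
Integrate the growing component backward from $t+L$, and the decaying one
forward from $t-L$. This gives, with an absolute $C$,
\[
|G(t)|\le\frac Cb\sum_\pm|G(t\pm L)|
+C\int_{t-L}^{t+L}\bigl(|\nabla u-A_0||G|+|\nabla f|\bigr)\dd t'.
\]
Take $L^p$ norms over the particles and recall that the flow preserves area.
Split $\nabla u-A_0$ into $A(t',r)-A_0$ and $\nabla u-A(t',r)$, and apply
\eqref{3.5} and H\"older's inequality to the second part. We obtain
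\begin{multline}\label{3.10}
b^{-\e/2}m(t,r/b)\le\frac Cb\sum_\pm m(t\pm L,r)\\
+C_\e\int_{t-L}^{t+L}\Bigl(h\,m+D\,\|\nabla y\|_{L^2(B_r)}
+r^{1-2/p}\|\nabla f\|_{L^p(B_r)}\Bigr)\dd t',
\end{multline}
where $h,m,D$ are evaluated at $(t',r)$.

The first two terms in the integral contribute $o(1)r^{1-\e}$, by
\eqref{3.7}, \eqref{3.8} and $[\|\nabla y\|_{L^2(B_r)}]\le C\delta^{1/2}$.
For the viscous part of $f$, interpolate on $B_r$ with
$\vartheta=2/(s-1)$:
\[
\mu\,r^{1-2/p}\|\nabla^3y\|_{L^p(B_r)}
\le C\nu\bigl(r^{-2}m+m^{1-\vartheta}N^{2+\vartheta}\bigr).
\]
As $r\ge1/N$, its contribution is at most
$C\nu N^{2+2\vartheta}r^{1-\e}=o(1)r^{1-\e}$. The other parts of $f$
contribute $O(\nu^{1/3}r)$. Thus
\[
[m(\cdot,r/b)]_{I_{i+1}}\le b^{\e/2}\bigl(2C/b+o(1)\bigr)r^{1-\e}.
\]
This is at most $(r/b)^{1-\e}$ if $b$ is large and then $\delta$ is small.
The claim follows. The last interval contains $I=[-T+\ell,T-\ell]$.

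{\it Step 4: The smallest scale.} Let $r\in[1/(bN),1/N)$ be the last radius.
Then $[m(\cdot,r)]_I+[D(\cdot,r)]_I\le CN^{-1+\e}$. After rescaling $B_r$ to
the unit disc, the top-order norms are at most $Cr^{s-1}N^s\le CN$. The
Gagliardo--Nirenberg inequality, whose exponent is at most
$(n+1)/(s-1)\le\e/2$, gives
\begin{equation}\label{3.11}
\Bigl[\sup_{B_r}\bigl(|\nabla^jy|+|\nabla^{j+1}u|\bigr)\Bigr]_I
\le CN^{j-1+2\e},\qquad1\le j\le n .
\end{equation}
In particular, $[D(\cdot,r')]_I\le Cr'N^{2\e}$ for $r'\le r$. Together with
\eqref{3.8}, this shows that
\[
h(t):=C|A(t,r_0)-A_0|+C\sum_{i\ge0}D(t,2^{-i}r_0)
\]
satisfies $[h]_I=o(1)$. By \eqref{3.5} and \eqref{3.6}, inequality
\eqref{3.2} holds on $I$. It implies $|\nabla u(t,X)-A_0|\le h(t)$.

{\it Step 5: Derivatives of odd order.} Put $J_j(t)=\nabla^jy(t,X(t))$ and
differentiate \eqref{3.9} $j$ times. Then $\dot J_j$ is the sum of three
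terms:
\begin{itemize}
\item the action of $-\nabla u(t,X)^{\mathsf T}$ on each index of $J_j$;
\item contractions of $\nabla^iu$ with $J_{j+1-i}$, for $2\le i\le j$;
\item $\nabla^jf$, whose main part is $\mu$ times a trace of $J_{j+2}$.
\end{itemize}
The action of $A_0^{\mathsf T}$ on $j$-tensors has eigenvalues
$\lambda(j-2i)$, $0\le i\le j$. These do not vanish if $j$ is odd, so
Lemma~\ref{L:3.1} applies for odd $j\in[3,n-2]$. By \eqref{3.11}, all source
terms except the trace of $\mu J_{j+2}$ have integrals $O(N^{j-2+4\e})$ over
unit intervals.

Let $T_n=T-\ell$ and $T_j=T_{j+2}-4\ell$. Since $|J_j|\le CN^{j+2}$ at all
times, the boundary terms at $\pm T_{j+2}$ contribute $O(N^{j-2})$ on
$[-T_j,T_j]$. Hence
\[
\sup_{|t|\le T_j}|J_j|\le CN^{j-2+4\e}+C\nu\sup_{|t|\le T_{j+2}}|J_{j+2}| .
\]
Iterating and using $\nu N^2\le1$, we find
\[
\sup_{|t|\le T_3}|J_3|\le CN^{1+4\e}+C(\nu N^2)^{(n-3)/2}N^5\le CN^{1+4\e}.
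\]
Since $T_3\ge20\ell$, this proves \eqref{3.3}.
\end{proof}

\subsection{Response to a kick}\label{S:3.3}

\begin{lemma}\label{L:3.3}
Let $w$ be a regular $2\delta$-episode. Let $w'$ be the solution with the
same $\xi$ and the same past whose kick exceeds that of $w$ by $g'+g''$,
where $g'\in V$. Put $v=w'-w$, and let $\e_1\in(0,1/4]$. If
$\delta\le\delta(\e_1)$, then, as long as $\|v\|\le\delta$,
\[
\|v-\chi g'\|+|K(v-\chi g')|_\infty
\le C(\e_1)\bigl(\delta|g'|_\infty+|g''|_\infty\bigr)e^{\e_1t}.
\]
The constant depends only on $\e_1$.
\end{lemma}

\begin{proof}
Put $\tilde v=v-\chi g'$, $u'=Kw'$ and $z'=w'-a$, so that
$\|z'\|\le3\delta$. Since $B(a,g')+B(g',a)=0$, we have $\tilde v(0)=0$ and
\begin{equation}\label{3.12}
\p_t\tilde v+u'\cdot\nabla\tilde v-\mu\Delta\tilde v
=(F_1-K\tilde v\cdot\nabla a)+(F_2-K\tilde v)\cdot\nabla z,
\end{equation}
where $F_1=\chi'g''-\chi(Kz'\cdot\nabla g'+\mu g')$ and $F_2=-\chi Kg'$.

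Let $\omega(t)=\sqrt\ell\,\|\nabla z\|+\nu$. By \eqref{1.5},
$\int_0^t\omega\le C\delta(1+t)$. Therefore
\[
\Sigma(t):=\int_0^t\bigl(|F_1|_4+\omega|F_2|_\infty\bigr)
\le C\delta|g'|_\infty(1+t)+|g''|_\infty .
\]

Set $U=|K\tilde v|_\infty$ and $Y^2=q(\tilde v)+\kappa^2\|\Pi\tilde v\|^2$,
where $\kappa\in(0,1)$ and $q$ is Marchioro's function. The operator
$B(a,\cdot)+B(\cdot,a)$ is skew-symmetric for the form $q$, and it vanishes
on $V$. The term $Kz'\cdot\nabla\tilde v$ preserves the $L^2$ norm, and it
contributes $O(\delta\|\tilde v\|^2)$ to the derivatives of
$\|\tilde v\|_{-1}^2$ and $\|\Pi\tilde v\|^2$. Hence
\[
\dot Y\le C(\kappa+\delta\kappa^{-2})Y+C\omega U
+C\bigl(\|F_1\|+\omega|F_2|_\infty\bigr).
\]
Choose $\kappa$ and then $\delta$ so that the coefficient of $Y$ is at most
$\e_1/4$.

To bound $U$, write $\tilde v=v_1+v_2$, where $v_1$ and $v_2$ solve the
advection--diffusion equations with the two sources in \eqref{3.12} and zero
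initial data. Their $L^p$ norms are bounded by the time integrals of the
$L^p$ norms of the sources. Splitting the Biot--Savart kernel at distance
$\nu^4$ gives
\[
|Kv_1|_\infty\le C|v_1|_4,\qquad
|Kv_2|_\infty\le C\sqrt\ell\,\|v_2\|+C\nu^2|v_2|_4 .
\]
Since $|K\tilde v|_4\le C\kappa^{-1}Y$ and
$\nu^2|\nabla z|_4\le C\nu^2N^2\le C\nu$, we get
\[
U(t)\le C\Sigma(t)+C\int_0^t\bigl(\kappa^{-1}Y+\omega U\bigr).
\]
For a small $\kappa'=\kappa'(\e_1)$, the sum $Z=Y+\kappa'U$ thus satisfies
\[
Z(t)\le C\Sigma(t)+\int_0^t\bigl(\e_1/2+C(\e_1)\,\omega\bigr)Z .
\]
Gronwall's inequality completes the proof when $\delta$ is small.
\end{proof}

\section{Proof of the loss of regularity}\label{S:4}

Let $w$ be a regular $\delta$-episode without kick. Suppose that at least
$99$ per cent of the members of each family are regular. We derive a
contradiction. From Step~2 on, the constants $C$ are absolute unless they
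multiply an explicit power of $\nu$. The absolute constant $M$ is chosen in
Step~4. We take $\tau$ small, depending on $k_*$.

\smallskip
{\it Step 1: Regular members are episodes.} Apply Lemma~\ref{L:3.3} with
$C_0\e_1<1/2-\gamma'$. A continuity argument shows that every member $w'$ of
a family satisfies $\|w'-w\|\le\nu^{\gamma'}$ on $[-T,T]$. If $w'$ is
regular, interpolation gives
\[
\|\nabla(w'-w)\|\le2\nu^{\gamma'(1-1/s)-\gamma},
\]
which is a positive power of $\nu$. Hence $w'$ is a $2\delta$-episode with
the same $\bar\alpha_j$. For $w$ and for each regular member, fix a
trajectory given by Proposition~\ref{P:3.2}. Any two of them are at distance
at most $C\delta$. Denote by $X$ the trajectory of $w$.

Now choose $g_1\in\{\cos x_1,\sin x_1\}$ and
$g_2\in\{\cos(k_*\cdot x),\sin(k_*\cdot x)\}$ so that
\begin{equation}\label{4.1}
|\p_1g_1(x_*(0))|\ge2^{-1/2},\qquad
|e_-\cdot\nabla g_2(X(0))|\ge2^{-1/2}|k_*| .
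\end{equation}
For $\iota\in\{0,1\}$, let $\mathcal S_\iota$ be the set of $\sigma$ for
which the solution with kick $\theta(\sigma g_1+\iota g_2)$ is regular. Let
$X_{\iota,\sigma}$ be the corresponding trajectory.

\smallskip
{\it Step 2: The gradient is determined by the kick.} Consider a regular
member with kick $g$ and trajectory $X'$. The vector
$G(t)=\nabla y(t,X'(t))$ solves
\[
\dot G=-(\nabla u)^{\mathsf T}G+\chi'\nabla g+\mu\nabla\Delta w
-\nabla(u\cdot\nabla\xi).
\]
By \eqref{3.3} and the choice of $\e$, the viscous term is
$O(\nu N^{1+4\e})$, which is smaller than $\theta$. The last term is at most
$C\theta(1+|t|)(1+h+\|\nabla z\|)$. At $t=\pm20\ell$ we have $|G|\le CN^3$.
So Lemma~\ref{L:3.1} on $[-20\ell,20\ell]$ gives
\begin{equation}\label{4.2}
\Bigl|e_-\cdot G(0)+\frac1\tau\int_0^\tau e^{-\lambda t}\,
e_-\cdot\nabla g(X'(t))\,\dd t\Bigr|\le C\theta+o(1)|\nabla g|_\infty .
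\end{equation}
Note that $G(0)=\nabla w(0,X'(0))$, and that the function $w(0)$ is the same
for all members.

\smallskip
{\it Step 3: Displacement of the trajectory.} Take two regular solutions,
each equal to $w$ or to a member of a family. Let $v$ be their difference,
and $d$ the difference of their trajectories. By \eqref{3.2},
\[
\dot d=(A_0+M_1(t))d+Kv(t,X'(t)),\qquad|M_1|\le h,
\]
where $X'$ is the second trajectory. Suppose the kicks differ by
$\theta(\sigma g_1+\iota g_2)$. Lemma~\ref{L:3.3} with $\e_1=1/4$ and the
bound $|X'(t)-x_*(0)|\le C\delta(1+t)$ give, for $t\ge0$,
\[
\bigl|Kv(t,X'(t))-\theta\sigma\chi(t)Kg_1(x_*(0))\bigr|
\le C\theta(\delta|\sigma|+\iota)e^{t/4}.
\]
For $t\le0$ we have $v=0$. By Lemma~\ref{L:3.1},
$|d(0)|\le C\theta(|\sigma|+\iota)+\nu^9$ and
\begin{equation}\label{4.3}
\bigl|\theta^{-1}\uu(d(0))-c\sigma\bigr|
\le\bigl(C\tau+o(1)\bigr)|\sigma|+C\iota+\nu^8,
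\end{equation}
where $c=-\lambda^{-1}\uu\bigl(Kg_1(x_*(0))\bigr)$. Since
$Kg_1=(0,-\p_1g_1)$, it follows from \eqref{3.1} and \eqref{4.1} that
$(2\alpha_*)^{-1/2}\le|c|\le1$. We take $\tau$ and $\delta$ so small that the
coefficient of $|\sigma|$ on the right of \eqref{4.3} is at most $|c|/100$.

\smallskip
{\it Step 4: Two trajectories almost meet.} Put
\[
d_\iota(\sigma)=\theta^{-1}\uu\bigl(X_{\iota,\sigma}(0)-X(0)\bigr).
\]
For distinct $\sigma,\sigma'\in\mathcal S_\iota$, inequality \eqref{4.3}
gives
\[
|d_\iota(\sigma)|\le1.01|c|M+C,\qquad
|d_\iota(\sigma)-d_\iota(\sigma')|\ge0.98|c|\nu^3 .
\]
Thus, for each $\iota$, the open intervals of length $0.98|c|\nu^3$ centred
at the points $d_\iota(\sigma)$ are disjoint. Their total length is at least
$1.9|c|M$. For both values of $\iota$ they lie in one interval of length
$2.02|c|M+2C+1$. If $M$ is a large absolute constant, an interval of the
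first collection must meet one of the second. So there are
$\sigma_0\in\mathcal S_0$ and $\sigma_1\in\mathcal S_1$ with
\[
|d_0(\sigma_0)-d_1(\sigma_1)|\le\nu^3 .
\]

Write $X_\iota=X_{\iota,\sigma_\iota}$. For $t\le0$, both are trajectories
of the same velocity field. Lemma~\ref{L:3.1} on $[-20\ell,0]$ with $F=0$
gives
\[
|X_1(0)-X_0(0)|\le C\theta\nu^3+C\nu^{10}.
\]
Since $|\nabla^2w(0)|_\infty\le CN^4\le C\nu^{-2}$, we conclude that
\begin{equation}\label{4.4}
|\nabla w(0,X_1(0))-\nabla w(0,X_0(0))|\le\theta .
\end{equation}

\smallskip
{\it Step 5: Conclusion.} For $0\le t\le\tau$ we have
$|X_1(t)-X(0)|\le C\sqrt\tau+CM\theta+\nu^9$. Choose $\tau$ so that
$|k_*|^2\sqrt\tau\le1$. Then \eqref{4.1} and \eqref{4.2} give
\begin{align*}
|e_-\cdot\nabla w(0,X_0(0))|&\le C(M+1)\theta,\\
|e_-\cdot\nabla w(0,X_1(0))|&\ge\bigl(|k_*|/2-C(M+1)\bigr)\theta .
\end{align*}
These bounds contradict \eqref{4.4} as soon as $|k_*|$ exceeds an absolute
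constant $k_0$. This proves the loss of regularity, and with it
Theorems~\ref{T:1.1} and~\ref{T:1.2} and the Main Theorem. \qed

\end{document}
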